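\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[utf8]{inputenc}
\usepackage[margin=0.9in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\re}{\operatorname{Re}}

\title[Global stabilization of the KdV equation]{Rapid and small-time global stabilization of the Korteweg-de Vries equation from the right endpoint on a finite domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Korteweg-de Vries (KdV) equation on an interval of arbitrary length, with Dirichlet and Neumann controllers at the right endpoint. \"Ozsar{\i} and Batal stabilized this system at a small exponential rate and for small data. We remove both restrictions. For each $r>0$ we construct a time-independent boundary feedback under which every solution of the nonlinear equation satisfies $\|u(t)\|_{L^2}\le Ce^{-rt}\|u_0\|_{L^2}$, with $C$ independent of $u_0$. For small data, every rate is also achieved by a linear integral feedback with an analytic kernel, which answers a question of those authors. We then prove that the two controllers can steer any $L^2$ state exactly to any other in an arbitrarily short time. This solves the small-time global boundary controllability problem for KdV. The proof combines rapidly oscillating inputs with the Miura and Darboux transformations. Finally, we find the supremum of the rates attainable with the Dirichlet controller alone.
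\end{abstract}

\maketitle

\section{Introduction}
Let $L>0$ and $\Omega=(0,L)$. The subject of this paper is the stabilization of the KdV equation on $\Omega$ by inputs acting at $x=L$. The linearised plant is
\begin{equation}\label{lin}
\begin{cases}
u_t+u_x+u_{xxx}=0 & \text{in }\Omega\times\R_+,\\
u(0,t)=0,\ u(L,t)=U(t),\ u_x(L,t)=V(t) & \text{in }\R_+,\\
u(x,0)=u_0(x) & \text{in }\Omega,
\end{cases}
\end{equation}
and the nonlinear plant consists of the same initial and boundary conditions together with
\begin{equation}\label{kdv}
u_t+u_x+u_{xxx}+uu_x=0.
\end{equation}
The state $u$ and the inputs $U,V$ are real valued. We ask how fast, and from how far away, the inputs can bring $u$ to rest.

Local exact controllability is well understood. It holds with $V$ alone \cite{Ros} or with $U$ alone \cite{GG10,NgD} when $L$ avoids a corresponding discrete set of critical lengths, and with both inputs for every $L$ \cite{Ros,GG08}. If $u(0,t)$ is a third input, it also holds near smooth trajectories \cite{Zha}.

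Local stabilization at an arbitrary rate was obtained from the left endpoint in \cite{CC13}, and in small time in \cite{Xia}. With Neumann-type inputs at the right endpoint, arbitrary rates are known for noncritical lengths \cite{CC09,CL,NgS}. A class of critical lengths is treated, without a prescribed rate, in \cite{CRX}. All the nonlinear results just listed need small data. Large data can be handled by interior damping \cite{PVZ,Paz}.

\subsection{Motivation}
Without control, solutions need not decay. The linear plant has undamped modes at critical lengths \cite{Ros}, and the nonlinear plant can have nonzero stationary solutions even at noncritical ones \cite{DN}. For every $L$, \"Ozsar{\i} and Batal \cite{OB} found a smooth kernel $k$ such that the feedback
\begin{equation}\label{integral}
U(t)=\int_0^Lk(L,y)u(y,t)\,dy,\qquad V(t)=\int_0^Lk_x(L,y)u(y,t)\,dy
\end{equation}
gives
\begin{equation}\label{decay}
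\|u(t)\|_{L^2(\Omega)}\le Ce^{-rt}\|u_0\|_{L^2(\Omega)},\qquad t\ge0,
\end{equation}
for some $r>0$. Their rate is small: the best value they tabulate for $L=2\pi$ is about $0.018$. In the nonlinear case $u_0$ must be small too. They left the following question open.

\begin{prob}\label{p1}
Can a feedback of the form \eqref{integral} achieve any prescribed rate, for any length?
\end{prob}

They also studied the second order law $U=u_{xx}(L,t)$, and proved decay for the equation $u_t+u_{xxx}=0$. The statement one would most like to have is free of all smallness assumptions; the lack of such boundary feedbacks is pointed out in \cite[Section 8]{MC}.

\begin{prob}\label{p2}
Given $L$ and $r$, is there a feedback at the right endpoint under which all solutions of \eqref{kdv} satisfy \eqref{decay} with one constant $C$?
\end{prob}

The limiting case $r=\infty$ is a question of controllability.

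\begin{prob}\label{p3}
Can every state of \eqref{kdv} be steered to zero, or to any other state, in an arbitrarily short time?
\end{prob}

As far as we know, this has been open even with three boundary inputs; see \cite[Open Problems 5.2 and 5.3]{CRZ}. The closest result is due to Chapouly \cite{Cha}. She proved small-time global controllability using inputs at both endpoints and an additional force, constant in $x$, acting on the whole interval. We answer all three questions affirmatively.

\subsection{Slowly varying gains and moving windows}
For Problem \ref{p1} we replace backstepping by classical modal control \cite{Tri}. This is possible because the semigroup is compact. For Problem \ref{p2} we start from a dissipative second order boundary condition, similar to those of \cite{LK,OB}. An identity for $\int xu\,dx$ shows that it damps large solutions as fast as we wish. Near the origin we add a modal feedback, whose gain is switched on slowly as a function of $\log\|u\|_{L^2}$.

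Our approach to Problem \ref{p3} is in the spirit of Coron's return method \cite{Cor}. Let $v$ solve \eqref{kdv} on the whole line, and observe it through a window $(\gamma(t),\gamma(t)+L)$. An interior force such as Chapouly's lets one move this window at will. We produce the motion instead by a wave of very high frequency sent in from $x=L$. The boundary layer of this wave at $x=0$ imposes the constraint
\begin{equation}\label{path}
\dot\gamma(t)=\tfrac13v(\gamma(t),t)>0.
\end{equation}
The differential equation in \eqref{path} is also the one obeyed by the zeros of solutions of the Lax system at energy $1/4$. A fast soliton carries each of these zeros to the next one. Finitely many solitons therefore move the window, in a short time, from a copy of the initial state to a copy of the target. The special role of the energy $1/4$ under Dirichlet conditions was observed by Zhuo and Liu \cite{ZL}, who used it to obtain obstructions when $U=0$.

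\subsection{Main results}
We write $H=L^2(\Omega)$, with norm $\|\cdot\|$ and inner product $(\cdot,\cdot)$, and
\[
X_T=C([0,T];H)\cap L^2(0,T;H^1(\Omega)).
\]
Inputs are called \emph{admissible} if $U$ is piecewise $H^1$ on $[0,T]$ and $V\in L^2(0,T)$. Solutions are understood in the usual weak sense, recalled in \eqref{weak}. In all statements $L>0$ is arbitrary.

\begin{thm}[Well-posedness]\label{thmW}
Let $T>0$ and $u_0\in H$.
\begin{enumerate}
\item[(i)] For fixed admissible inputs, \eqref{kdv} has a unique solution $u\in X_T$. The map $u_0\mapsto u$ is continuous, and bounded on bounded sets.
\item[(ii)] Let $\mu\ge1$, and let $F=(F_1,F_2):H\to\R^2$ be Lipschitz with $F(0)=0$. Then \eqref{kdv} with the feedback
\begin{equation}\label{law}
U(t)=\frac1\mu\Big(u_{xx}(L,t)+\frac13u(L,t)^2-F_1(u(t))\Big),\qquad V(t)=F_2(u(t))
\end{equation}
has a unique solution $u\in X_T$. If $\|u_0\|\le R$, then $\|u\|_{X_T}\le C\|u_0\|$, where $C$ depends only on $L,\mu,T,R$ and the Lipschitz constant of $F$.
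\end{enumerate}
\end{thm}

\begin{thm}[Stabilization]\label{thmS}
Let $r>0$.
\begin{enumerate}
\item[(i)] There are $\mu\ge1$, a smooth Lipschitz map $F$ with $F(0)=0$, and $C>0$ such that the solution of \eqref{kdv}, \eqref{law} satisfies \eqref{decay} for every $u_0\in H$.
\item[(ii)] There is a real analytic kernel $k$ such that \eqref{lin}, \eqref{integral} has a unique global solution for every $u_0\in H$, and \eqref{decay} holds. The same is true for \eqref{kdv}, \eqref{integral} when $\|u_0\|$ is small enough.
\end{enumerate}
\end{thm}

\begin{thm}[Arbitrarily short time]\label{thmT}
Let $T>0$.
\begin{enumerate}
\item[(i)] For all $u_0,u_1\in H$ there are admissible inputs for which the solution of \eqref{kdv} satisfies $u(T)=u_1$.
\item[(ii)] If $u_1=0$, they can be chosen so that $\|u(t)\|\le C\|u_0\|$ on $[0,T]$, where $C$ depends only on $L$ and $T$.
\end{enumerate}
\end{thm}

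\begin{rem}
The law \eqref{law} has no memory and no explicit dependence on time, but it is nonlinear and of second order. We do not claim that the linear law \eqref{integral} stabilizes large solutions of \eqref{kdv}. The inputs in Theorem \ref{thmT} are computed from the initial state and are not given by a static feedback. The constants come in part from compactness arguments and are not explicit.
\end{rem}

Theorems \ref{thmS} and \ref{thmT} are proved in Sections \ref{secS} and \ref{secT}. Both proofs use Section \ref{secW}, which is independent of them and contains the proof of Theorem \ref{thmW}. Section \ref{secOne} treats a single controller.

\section{Stabilization}\label{secS}
We first build the gains for the linear equation, and then turn to \eqref{kdv}.

\subsection{Linearised model}\label{secLin}
Consider
\begin{equation}\label{inh}
u_t+u_x+u_{xxx}=f,\qquad u(0,t)=0,\quad u_x(L,t)=V(t),\quad u(\cdot,0)=u_0,
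\end{equation}
completed by one of the conditions
\[
\text{(D)}\quad u(L,t)=U(t),\qquad\qquad \text{(R)}\quad u_{xx}(L,t)-\mu u(L,t)=Z(t).
\]
In case (R) we still write $U$ for the trace $u(L,\cdot)$. Let $A=-\partial_x-\partial_x^3$, defined on the $H^3$ functions that satisfy the homogeneous boundary conditions. Its adjoint is $A^*=\partial_x+\partial_x^3$, with the conditions $\varphi(0)=\varphi'(0)=0$ and
\[
\text{(D)}\quad\varphi(L)=0,\qquad\qquad\text{(R)}\quad\varphi''(L)+(\mu+1)\varphi(L)=0.
\]
In both cases,
\begin{equation}\label{diss}
\re(A^*\varphi,\varphi)=-(\mu+\tfrac12)|\varphi(L)|^2-\tfrac12|\varphi'(L)|^2,\qquad\varphi\in D(A^*).
\end{equation}
In case (D), put $c=(U,V)$ and $\mathbf b(\varphi)=(-\varphi''(L),\varphi'(L))$. In case (R), put $c=(Z,V)$ and $\mathbf b(\varphi)=(-\varphi(L),\varphi'(L))$. A \emph{solution} is a function $u\in X_T$ with initial value $u_0$ such that
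\begin{equation}\label{weak}
\frac d{dt}(u,\varphi)=(u,A^*\varphi)+(f,\varphi)+c\cdot\mathbf b(\varphi)\qquad\text{for all }\varphi\in D(A^*).
\end{equation}
For \eqref{kdv} we take $f=-uu_x$. The law \eqref{law} means case (R) with $Z=F_1(u)-\frac13U^2$ and $V=F_2(u)$.

By Proposition \ref{propL}, $A$ generates a contraction semigroup $S(t)$. Moreover, if $t>0$ and $\|u_0\|\le1$, then $\|S(s)u_0\|_{H^1}\le C_t$ for some $s\in[0,t]$. Hence $S(t)u_0$ lies in the compact set $\{S(s')y:0\le s'\le t,\ \|y\|_{H^1}\le C_t\}$. Thus $S(t)$ is compact for $t>0$.

Fix $r'>r$. By the spectral theory of compact semigroups, the generalized eigenfunctions of $A^*$ with eigenvalues in $\{\re\lambda\ge-r'\}$ span a finite-dimensional space $Y$. Its complement $Y^\perp$ is invariant under $S(t)$, and
\begin{equation}\label{tail}
\|S(t)y\|\le Ce^{-r't}\|y\|,\qquad y\in Y^\perp.
\end{equation}
The space $Y$ is invariant under conjugation and consists of exponential polynomials. Choose a real orthonormal basis $\varphi_1,\dots,\varphi_n$ and put $\Pi u=((u,\varphi_i))_{i\le n}$. (If $Y=\{0\}$, all the gains below are zero.) By \eqref{weak}, $z=\Pi u$ solves
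\begin{equation}\label{modes}
\dot z=Mz+Bc+\Pi f,
\end{equation}
where $A^*\varphi_i=\sum_jM_{ij}\varphi_j$ and the rows of $B$ are the vectors $\mathbf b(\varphi_i)$.

\begin{lem}\label{lemK}
The pair $(M,B)$ is controllable. In case (R) there is a smooth family of matrices $K_\sigma$, $0\le\sigma\le1$, such that $K_0=0$ and the spectrum of $M+BK_\sigma$ lies in $\{\re\lambda<-\sigma r\}$.
\end{lem}

\begin{proof}
A left eigenvector $\xi$ of $M$ gives an eigenfunction $\varphi=\sum\xi_i\varphi_i$ of $A^*$, and $\xi^\top B=\mathbf b(\varphi)$. If $\mathbf b(\varphi)=0$, then $\varphi(L)=\varphi'(L)=\varphi''(L)=0$, which is impossible for a nonzero solution of a third order linear ODE. The Hautus test gives controllability.

In case (R), the same observation and \eqref{diss} show that $M$ is Hurwitz. Put $M_\sigma=M+\sigma rI$. The Riccati equation
\[
M_\sigma^\top Q+QM_\sigma-QBB^\top Q+\sigma I=0
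\]
has exactly one symmetric solution $Q_\sigma$ for which $M_\sigma-BB^\top Q_\sigma$ is Hurwitz. For $\sigma>0$ this is the linear-quadratic theory \cite[Chapter 8]{Son}, and for $\sigma=0$ the solution is $Q_0=0$. The derivative of the left side with respect to $Q$ at $Q_\sigma$ is the Lyapunov operator of that Hurwitz matrix, so it is invertible. By the implicit function theorem, $Q_\sigma$ is smooth on $[0,1]$. Take $K_\sigma=-B^\top Q_\sigma$.
\end{proof}

\begin{lem}\label{lemC}
Let $0\le\alpha\le r$, and let $K$ range over a compact set of matrices for which the spectrum of $M+BK$ lies in $\{\re\lambda<-\alpha\}$. Impose $c=K\Pi u+\tilde c$ in \eqref{inh}, with $\tilde c=0$ in case (D). There is a unique solution, and
\begin{equation}\label{closed}
\|u\|_{X_T}\le C_T\big(\|u_0\|+\|f\|_{L^1(0,T;H)}+\|\tilde c\|_{L^2(0,T)}\big).
\end{equation}
If $f=0$ and $\tilde c=0$, then $\|u(t)\|\le Ce^{-(\alpha+\varepsilon)t}\|u_0\|$ for some $\varepsilon>0$. All constants are uniform in $K$.
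\end{lem}

\begin{proof}
Solve \eqref{modes} with $c=Kz+\tilde c$ and $z(0)=\Pi u_0$. Since $z\in W^{1,1}(0,T)$, this $c$ is an allowed input in Proposition \ref{propL}. The resulting solution has $\Pi u=z$, by uniqueness for \eqref{modes}. Every closed loop solution arises in this way, and \eqref{closed} follows.

Now let $f=0$ and $\tilde c=0$. Then $|z(t)|\le Ce^{-(\alpha+\varepsilon)t}\|u_0\|$ for some $\varepsilon\in(0,r'-\alpha)$. Let $y_j$ be the orthogonal projection of $u(j)$ on $Y^\perp$. Proposition \ref{propL} on $[j,j+1]$ gives $y_{j+1}=S(1)y_j+d_j$, where $d_j\in Y^\perp$ and $\|d_j\|\le C|z(j)|$. Summing with the help of \eqref{tail} gives the decay at integer times, and \eqref{closed} gives it at all times.
\end{proof}

In case (D), use pole placement to choose $K$ so that the spectrum of $M+BK$ lies in $\{\re\lambda<-r\}$. The law $c=K\Pi u$ reads $U=(u,p)$, $V=(u,q)$ with real $p,q\in Y$. This is \eqref{integral} with
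\begin{equation}\label{kernel}
k(x,y)=p(y)+(x-L)q(y).
\end{equation}
Lemma \ref{lemC} now proves the linear part of Theorem \ref{thmS}(ii).

\begin{rem}
In case (R), Lemma \ref{lemC} applies with $K=0$ and $\alpha=0$. Taking $\mu=1$, we see that $U=u_{xx}(L,t)$, $V=0$ stabilizes \eqref{lin} exponentially. This settles the linear part of the question raised in \cite[Section 4.2]{OB}.
\end{rem}

\subsection{Nonlinear model}
\begin{proof}[End of the proof of Theorem \ref{thmS}(ii)]
Keep the kernel \eqref{kernel}. Choose $T_1$ so that the linear closed loop flow at time $T_1$ has norm at most $\frac12e^{-rT_1}$. For small $u_0$, the estimates \eqref{closed} and \eqref{bil} and the contraction principle give a solution with $\|u\|_{X_{T_1}}\le C\|u_0\|$. It differs from the linear solution by at most $C\|u_0\|^2$ in $X_{T_1}$. Hence $\|u(T_1)\|\le e^{-rT_1}\|u_0\|$ for small $u_0$, and we iterate. Uniqueness follows from the same two estimates on short intervals.
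\end{proof}

For large data we need the following case of the unique continuation theorem of Saut and Scheurer \cite{SS}.

\begin{itemize}
\item[(UC)] \emph{Let $I$ be an open interval and let $b$ be bounded. If $y\in L^2(I;H^3(0,L+1))$ solves $y_t+y_{xxx}+by_x=0$ and vanishes for $x>L$, then $y=0$.}
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thmS}(i)]
In Steps 1 and 2 we study \eqref{law} with $F=0$. By \eqref{energyF},
\begin{equation}\label{energy0}
\frac d{dt}\|u\|^2+u_x(0,t)^2+(2\mu+1)U^2=0.
\end{equation}

\textbf{Step 1 - Large states.} Take $\varphi=x$, $f=-uu_x$ and $Z=-\frac13U^2$ in \eqref{test}. This gives
\[
\frac d{dt}\int_0^Lxu\,dx=\frac12\|u\|^2+\int_0^Lu\,dx-u_x(0,t)-L(\mu+1)U-\frac L6U^2.
\]
Integrate over $0<t<1$. By \eqref{energy0}, each term that is linear in $u$ contributes at most $C_\mu\|u_0\|$. Also $\int_0^1U^2dt\le\|u_0\|^2/(2\mu)$. Therefore
\[
\|u(1)\|^2\le\int_0^1\|u\|^2dt\le C_\mu\|u_0\|+\frac L{6\mu}\|u_0\|^2.
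\]
Fix $\mu=\max\{1,Le^{2r}/3\}$. Then there is $R\ge1$ such that $\|u(1)\|\le e^{-r}\|u_0\|$ whenever $\|u_0\|\ge R$. Consequently
\begin{equation}\label{large}
\|u(t)\|\le e^re^{-rt}\|u_0\|\qquad\text{as long as }\|u(t)\|\ge R.
\end{equation}

\textbf{Step 2 - Intermediate states.} We claim that for each $\rho>0$ there is $T_\rho$ such that $\|u_0\|\le R$ implies $\|u(T_\rho)\|\le\rho$. We argue by compactness and uniqueness, as in \cite{PVZ,Paz}.

If the claim fails, \eqref{energy0} and time translations give solutions $u^m$ on $[0,1]$ with $\rho\le\|u^m(t)\|\le R$ and $U^m\to0$ in $L^2(0,1)$. They are bounded in $X_1$, and $u^m_t$ is bounded in $L^2(0,1;H^{-2})$. By the Aubin--Lions lemma, a subsequence converges strongly in $L^2(0,1;H)$, and weakly in $L^2(0,1;H^1)$, to a nonzero function $u\in L^\infty(0,1;H)\cap L^2(0,1;H_0^1)$. Passing to the limit in \eqref{test}, we obtain
\[
\frac d{dt}(u,\varphi)=(u,\varphi'+\varphi''')-(uu_x,\varphi)\qquad\text{for all }\varphi\in H^3(\Omega)\text{ with }\varphi(0)=\varphi'(0)=0.
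\]
So the extension of $u$ by zero satisfies \eqref{weak} on $(0,L+1)$, in case (D), with $c=0$ and $f=-uu_x\in L^1_tL^2_x$. It is a solution by Proposition \ref{propL}, and it is smooth for $0<t<1$ by Lemma \ref{lemSm}. Then (UC) gives $u=0$, a contradiction.

\textbf{Step 3 - Small states.} Take $K_\sigma$ from Lemma \ref{lemK}, for the value of $\mu$ fixed above. Let $\chi:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For $\delta\in(0,1]$ define
\[
\sigma(u)=\chi(-\delta\log\|u\|),\qquad F(u)=K_{\sigma(u)}\Pi u,\qquad\rho=e^{-1/\delta},
\]
with $\sigma(0)=1$. Then $F=0$ for $\|u\|\ge\rho$, and $F=K_1\Pi$ for $\|u\|\le\rho^2$. The map $F$ is smooth. It is Lipschitz uniformly in $\delta$, because $\|D\sigma(u)\|\le C\delta/\|u\|$.

Let $S_\sigma(t)$ be the linear flow with $c=K_\sigma\Pi u$. By Lemma \ref{lemC} there is $T_1$ such that $\|S_\sigma(T_1)\|\le\frac14$ for all $\sigma$, and $\|S_1(T_1)\|\le\frac12e^{-rT_1}$. Let $u$ solve \eqref{kdv}, \eqref{law} with $0<\|u_0\|\le\rho$, and put $\sigma_0=\sigma(u_0)$. Theorem \ref{thmW} gives $\|u\|_{X_{T_1}}\le C_1\|u_0\|$. Apply \eqref{closed} to $u-S_{\sigma_0}(\cdot)u_0$, with
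\[
f=-uu_x,\qquad\tilde c=(K_{\sigma(u)}-K_{\sigma_0})\Pi u-(\tfrac13U^2,0).
\]
Using \eqref{L4} and \eqref{bil}, we get
\begin{equation}\label{frozen}
\|u(T_1)-S_{\sigma_0}(T_1)u_0\|\le C_2\Big(\|u_0\|+\sup_{t\le T_1}|\sigma(u(t))-\sigma_0|\Big)\|u_0\|.
\end{equation}
The constants $T_1,C_1,C_2$ do not depend on $\delta$.

Suppose that $\|u(t)\|>\frac12\|u_0\|$ on $[0,T_1]$. Then $\|u(t)\|/\|u_0\|$ stays in $[\frac12,C_1]$, so the supremum in \eqref{frozen} is at most $C_3\delta$. Fix $\delta$ so small that $C_2(\rho+C_3\delta)\le\frac14$. Then $\|u(T_1)\|\le\frac12\|u_0\|$, a contradiction. Thus the norm is halved at some time in $[0,T_1]$.

Next choose $\rho_1\in(0,\rho)$ with $C_1\rho_1\le\rho^2$ and $C_2\rho_1\le\frac12e^{-rT_1}$. If $\|u_0\|\le\rho_1$, then $\sigma(u(t))=1$ on $[0,T_1]$, and \eqref{frozen} gives $\|u(T_1)\|\le e^{-rT_1}\|u_0\|$. A fixed number of halvings leads from $\rho$ to $\rho_1$, and during them the norm is at most $C_1\|u_0\|$. Hence \eqref{decay} holds for $\|u_0\|\le\rho$.

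\textbf{Step 4 - Conclusion.} Let $u_0$ be arbitrary. Until $\|u(t)\|$ first reaches $\rho$, we have $F(u)=0$ and the norm does not increase. Above the level $R$ the solution obeys \eqref{large}. It then reaches the level $\rho$ within time $T_\rho$, after which Step 3 applies. So \eqref{decay} holds, with the constant of Step 3 multiplied by $e^{r(1+T_\rho)}$.
\end{proof}

\section{Stabilization in arbitrarily short time}\label{secT}
In this section we prove Theorem \ref{thmT}. A \emph{smooth trajectory} is a solution $u\in C^\infty(\overline\Omega\times[t_0,t_1])$ of the equation \eqref{kdv} with $u(0,t)=0$. Its traces at $x=L$ are admissible inputs, so in constructing one we may ignore the right endpoint. The main step is the following.

\begin{prop}\label{propO}
Let $O_0,O_1\subset H$ be nonempty open sets and let $T>0$. There is a smooth trajectory of duration at most $T$ that starts in $O_0$ and ends in $O_1$.
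\end{prop}

\subsection{Moving the window with solitons}
Let $\mathcal B_\tau$ be the set of real smooth functions on $\R\times[0,\tau]$ that are bounded together with each of their derivatives. We recall two classical facts.

First, if $v\in\mathcal B_\tau$ solves \eqref{kdv}, then for each $\lambda\in\R$ the Lax system
\begin{equation}\label{lax}
\psi_{xx}=-\Big(\lambda+\frac v6\Big)\psi,\qquad\psi_t=\frac{v_x}6\psi-\Big(1-4\lambda+\frac v3\Big)\psi_x
\end{equation}
is compatible. That is, every solution of the first equation at $t=0$ extends to a solution of both. For $\lambda=1/4$, the second equation shows that the zero set of $\psi$ is transported by the flow of $\dot x=v/3$.

Second, let $\kappa>0$ and $g(w)=2w^3-(1+6\kappa^2)w$. If
\begin{equation}\label{miura}
v=-6(w_x+w^2-\kappa^2),
\end{equation}
then Miura's identity \cite{Miu} reads
\begin{equation}\label{miuraid}
v_t+v_x+v_{xxx}+vv_x=-6(\partial_x+2w)\big(w_t+w_{xxx}-g(w)_x\big).
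\end{equation}
So $v$ solves \eqref{kdv} whenever $w$ solves the modified equation
\begin{equation}\label{mkdv}
w_t+w_{xxx}=g(w)_x.
\end{equation}

\begin{lem}\label{lemM}
Let $v\in\mathcal B_\tau$ solve \eqref{kdv}. For all large $\kappa$ there are solutions $w_\pm\in\mathcal B_\tau$ of \eqref{miura} and \eqref{mkdv} such that $w_\pm\mp\kappa$, $\partial_xw_\pm$ and $\partial_x^2w_\pm$ are uniformly $O(1/\kappa)$.
\end{lem}

\begin{proof}
For $w_\pm=\pm\kappa+p$, equation \eqref{miura} becomes $p=-(\partial_x\pm2\kappa)^{-1}(v/6+p^2)$. The inverse is a convolution in $x$ with a kernel of $L^1$ norm $1/(2\kappa)$. The contraction principle gives a bounded continuous solution $p=O(1/\kappa)$. Taking difference quotients in this equation, we see inductively that each derivative of $p$ exists and is $O(1/\kappa)$. By \eqref{miuraid}, the residual of $w_\pm$ in \eqref{mkdv} is a bounded solution of $y_x+2w_\pm y=0$ on $\R$. It vanishes because $\pm w_\pm\ge1$.
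\end{proof}

A \emph{chain of length} $n\ge0$ consists of
\begin{itemize}
\item a solution $v\in\mathcal B_\tau$ of \eqref{kdv},
\item a real nonzero solution $\psi$ of \eqref{lax} with $\lambda=1/4$,
\item smooth curves $\gamma_0<\dots<\gamma_n$ on $[0,\tau]$ that are consecutive zeros of $\psi(\cdot,t)$ and satisfy $v(\gamma_j(t),t)>0$ for all $j$ and $t$.
\end{itemize}
Each $\gamma_j$ then satisfies \eqref{path}. We say that the chain \emph{joins} $O_0$ to $O_1$ if
\[
v(\gamma_0(0)+\cdot\,,0)|_\Omega\in O_0\qquad\text{and}\qquad v(\gamma_n(\tau)+\cdot\,,\tau)|_\Omega\in O_1.
\]

\begin{lem}\label{lemA}
For some $n\ge1$ and $\tau\in(0,T]$, a chain of length $n$ joins $O_0$ to $O_1$.
\end{lem}

\begin{proof}
Pick $q_i\in O_i\cap C_c^\infty(\Omega)$ for $i=0,1$, and extend them by zero. For a potential $q$, let $\psi_q$ solve $\psi''+(\frac14+\frac q6)\psi=0$ with $\psi(0)=0$ and $\psi'(0)=1$. The function $\psi_{q_0}$ is sinusoidal for $x>L$, so it has a zero $z>L$. Put $q=q_0+q_1(\cdot-z)$. Then $\psi_q=\psi_{q_0}$ on $[0,z]$. Let $0=z_0<\dots<z_n=z$ be its zeros in this interval.

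We now make the potential positive at these zeros. Let $\beta\in C_c^\infty(\R)$ equal $1+\|q\|_{L^\infty}$ near $0$, and put
\[
q^\varepsilon(x)=q(x)+\sum_{j=0}^n\beta\big((x-z_j)/\varepsilon\big).
\]
Then $q^\varepsilon\to q$ in $L^2(\R)$ as $\varepsilon\to0$. Since $\psi_q(z_j)=0$, we have $\|(q^\varepsilon-q)\psi_q\|_{L^1}=O(\varepsilon^2)$. Gronwall's inequality gives $\psi_{q^\varepsilon}-\psi_q=O(\varepsilon^2)$ in $C^1$ on compact sets. The zeros are simple, so $\psi_{q^\varepsilon}$ has consecutive zeros $z_j^\varepsilon=z_j+O(\varepsilon^2)$, with $z_0^\varepsilon=0$. For small $\varepsilon$ it follows that
\[
q^\varepsilon(z_j^\varepsilon)\ge1,\qquad q^\varepsilon|_\Omega\in O_0,\qquad q^\varepsilon(z_n^\varepsilon+\cdot)|_\Omega\in O_1.
\]

The Cauchy problem for \eqref{kdv} on $\R$ with datum $q^\varepsilon$ has a solution $v$ that is smooth in time with values in every $H^m(\R)$ \cite{BS}. Extend $\psi_{q^\varepsilon}$ by \eqref{lax}, and let $\gamma_j$ be the integral curve of $\dot x=v/3$ starting at $z_j^\varepsilon$. By continuity, this is the required chain if $\tau$ is small.
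\end{proof}

\begin{lem}\label{lemB}
If a chain of length $n\ge1$ joins $O_0$ to $O_1$, then so does a chain of length $n-1$, with the same $\tau$.
\end{lem}

\begin{proof}
\textbf{Step 1 - Adding a soliton.} Let $\kappa$ be large. Direct substitution shows that a positive function $\phi$ solves \eqref{lax} with $\lambda=-\kappa^2$ if and only if $w=(\log\phi)_x$ satisfies \eqref{miura} and $(\log\phi)_t=g(w)-w_{xx}$. In that case $w$ solves \eqref{mkdv}. Conversely, since $w_\pm$ solve \eqref{mkdv}, they arise from such solutions $\phi_\pm$. We normalize these by $\phi_\pm(0,\tau/2)=1$. As $g(w_\pm)=\mp4\kappa^3+O(\kappa)$, we have on compact sets
\begin{equation}\label{ratio}
\log(\phi_+/\phi_-)=-8\kappa^3(t-\tau/2)+O(\kappa).
\end{equation}
Put $\phi=\phi_++\phi_-$, $\theta=\phi_+/\phi$ and $w=\phi_x/\phi=\theta w_++(1-\theta)w_-$. Then $w\in\mathcal B_\tau$, and $w$ solves \eqref{miura} and \eqref{mkdv} because \eqref{lax} is linear. Moreover,
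\begin{equation}\label{convex}
w_x=\theta(1-\theta)(w_+-w_-)^2+O(1/\kappa).
\end{equation}
Define the Darboux transform
\begin{equation}\label{darboux}
\tilde v=v+12w_x=-v+12(\kappa^2-w^2),\qquad\tilde\psi=\psi_x-w\psi.
\end{equation}
The function $\tilde v\in\mathcal B_\tau$ is the image of $-w$ under \eqref{miura}, so it solves \eqref{kdv}. The function $\tilde\psi$ solves \eqref{lax} for $\tilde v$ with $\lambda=1/4$. This is the classical Darboux covariance \cite{MS}, and it can be checked by substitution. We shall also use the identity
\begin{equation}\label{dx}
\tilde\psi_x+w\tilde\psi=-(\kappa^2+\tfrac14)\psi.
\end{equation}

\textbf{Step 2 - The new zeros.} As $x$ runs over $(\gamma_j(t),\gamma_{j+1}(t))$, the quotient $\tilde\psi/\psi=\psi_x/\psi-w$ goes from $+\infty$ to $-\infty$. By \eqref{dx}, its derivative at any zero equals $-(\kappa^2+\frac14)$. So it has exactly one zero $\tilde\gamma_j(t)$, which is smooth in $t$. Also $\tilde\psi=\psi_x\ne0$ on each $\gamma_j$. Hence $\tilde\gamma_0<\dots<\tilde\gamma_{n-1}$ are consecutive zeros of $\tilde\psi$.

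\textbf{Step 3 - Positivity.} Choose a neighborhood $\mathcal U$ of the curves $\gamma_j$ on which $v\ge c_0>0$. On $\{\gamma_0(t)\le x\le\gamma_n(t)\}\setminus\mathcal U$ we have $|\psi_x/\psi|\le C_0$. These choices do not depend on $\kappa$. Consider a point of $\tilde\gamma_j$. If it lies in $\mathcal U$, then $\tilde v\ge c_0-O(1/\kappa)$ there, by \eqref{convex}. Otherwise $|w|=|\psi_x/\psi|\le C_0$ there, and \eqref{darboux} gives $\tilde v\ge12(\kappa^2-C_0^2)-\|v\|_{L^\infty}$. In both cases $\tilde v>0$ for large $\kappa$.

\textbf{Step 4 - The ends.} Let $\kappa\to\infty$. By \eqref{ratio} and \eqref{convex}, $\tilde v\to v$ locally uniformly in $x$, both at $t=0$ and at $t=\tau$. Likewise $w\to+\infty$ at $t=0$, and $w\to-\infty$ at $t=\tau$. Since $\psi_x/\psi=w$ on $\tilde\gamma_j$, this forces
\[
\tilde\gamma_j(0)\to\gamma_j(0),\qquad\tilde\gamma_j(\tau)\to\gamma_{j+1}(\tau).
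\]
The sets $O_0$ and $O_1$ are open, so the new chain joins them for large $\kappa$.
\end{proof}

\subsection{Realizing the motion by oscillating inputs}
We work with \eqref{mkdv}, because the oscillations we need are bounded in the variable $w$.

We begin with an explicit solution operator. Let $s\ne0$ and $\re s\ge0$. The roots of $\nu^3=-s$ are $\nu_1=-s^{1/3}$ and $\nu_{2,3}=e^{\pm i\pi/3}s^{1/3}$, with the principal cube root. They satisfy $\re\nu_1\le-\frac12|s|^{1/3}$ and $\re\nu_{2,3}\ge0$. The function
\[
G(x)=\frac{e^{\nu_1x}}{3\nu_1^2}\quad(x>0),\qquad G(x)=-\frac{e^{\nu_2x}}{3\nu_2^2}-\frac{e^{\nu_3x}}{3\nu_3^2}\quad(x<0)
\]
is a fundamental solution of $\partial_x^3+s$, with $|G'|\le|s|^{-1/3}$ and $|G''|\le1$. For a complex function $P\in L^2(\Omega)$ and $h\in\mathbb C$, define $R=\mathcal R_s(P,h)$ by
\[
R(x)=\int_0^LG'(x-y)P(y)\,dy+\frac{e^{\nu_1x}}{\nu_1}\Big(h-\int_0^LG''(-y)P(y)\,dy\Big).
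\]
Then $R'''+sR=P'$ in $\Omega$ and $R'(0)=h$. With $C$ depending only on $L$,
\begin{equation}\label{ode}
|s|^{1/3}|R(x)|+|R'(x)|\le C\big(\|P\|+|h|e^{-|s|^{1/3}x/2}\big),\qquad x\in\overline\Omega.
\end{equation}
Conjugating $s$, $P$ and $h$ conjugates $R$.

Now let $\Gamma\ge1$ and $s=\Gamma+i\xi$. For a function $h$ of $t\in\R$, let $\hat h(\xi)$ be the unitary Fourier transform of $e^{-\Gamma t}h$. We use the norms
\[
|h|_\alpha=\big\||s|^\alpha\hat h\big\|_{L^2(\R)},\qquad[\eta]_\alpha=\sup_{x\in\overline\Omega}|\eta(x,\cdot)|_\alpha,\qquad\|P\|_*=\|e^{-\Gamma t}P\|_{L^2(\Omega\times\R)}.
\]
Let $\mathcal Z$ be the space of real functions in $C(\overline\Omega;e^{\Gamma t}H^{1/3}(\R))$, with the norm $[\,\cdot\,]_{1/3}$. For real $P$ and $h$ with $\|P\|_*+|h|_0<\infty$, define $\eta=\mathcal R(P,h)$ by $\hat\eta=\mathcal R_s(\hat P,\hat h)$. Then $\eta\in\mathcal Z$ and
\[
\eta_t+\eta_{xxx}=P_x\ \text{ in }\Omega\times\R,\qquad\eta_x(0,t)=h(t).
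\]
By \eqref{ode} and Plancherel's theorem, with $C$ independent of $\Gamma$,
\begin{align}
[\eta]_{1/3}&\le C(\|P\|_*+|h|_0),\label{Ra}\\
\Gamma^{1/6}[\eta]_0+\|\eta_x\|_*&\le C(\|P\|_*+|h|_{-1/6}).\label{Rb}
\end{align}
For \eqref{Rb} we used $|s|\ge\Gamma$ and $\int_0^Le^{-|s|^{1/3}x}dx\le|s|^{-1/3}$.

\begin{lem}\label{lemAv}
Let $v\in\mathcal B_\tau$ solve \eqref{kdv}, and let $\gamma$ satisfy \eqref{path} on $[0,\tau]$. There are smooth trajectories of duration less than $\tau$ whose initial and final states are arbitrarily close in $H$ to $v(\gamma(0)+\cdot\,,0)$ and $v(\gamma(\tau)+\cdot\,,\tau)$, respectively.
\end{lem}

\begin{proof}
Fix $\kappa$ and $w_+$ as in Lemma \ref{lemM}. We use a small parameter $\delta$ and a large frequency $N$. Constants denoted by $C$ do not depend on $\delta$, $N$ or $\Gamma$.

\textbf{Step 1 - An approximate solution.} Choose $\chi\in C_c^\infty(2\delta,\tau-2\delta)$ with $0\le\chi\le1$ and $\chi=1$ on $[3\delta,\tau-3\delta]$. Put
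\[
a(t)=\tfrac13\chi(t)\sqrt{v(\gamma(t),t)},\qquad\gamma_\delta(t)=\gamma(0)+\int_0^t3a^2\,dt',\qquad\bar w(x,t)=w_+(x+\gamma_\delta(t),t).
\]
By \eqref{path}, $a$ is smooth and $3a^2=\chi^2\dot\gamma$. Hence $|\gamma_\delta-\gamma|\le C\delta$. Also
\begin{equation}\label{mean}
\bar w_t+\bar w_{xxx}=\big(g(\bar w)+3a^2\bar w\big)_x,\qquad\bar w_x+\bar w^2-\kappa^2=-\tfrac16v(x+\gamma_\delta,t).
\end{equation}
Let $\omega=e^{-5\pi i/6}$ and $\Psi(X)=e^{iX}-(i/\omega)e^{\omega X}$. Since $\omega^3=-i$ and $i/\omega=e^{4\pi i/3}$, we have
\begin{equation}\label{Psi}
\Psi'''=-i\Psi,\qquad\Psi'(0)=0,\qquad|\Psi(0)|^2=3,\qquad\big||\Psi(X)|^2-1\big|\le Ce^{-X/2}\quad(X\ge0).
\end{equation}
In particular, $e^{iN^3t}\Psi(Nx)$ is annihilated by $\partial_t+\partial_x^3$. Set
\[
W_0=\bar w+a(t)\re\big(e^{iN^3t}\Psi(Nx)\big).
\]
Expanding in powers of $e^{iN^3t}$, with sums over $0<|j|\le3$, we can write
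\begin{align*}
g(W_0)&=g(\bar w)+3a^2|\Psi(Nx)|^2\bar w+\sum P_j(x,t)e^{ijN^3t},\\
W_0(0,t)^2&=\bar w(0,t)^2+\tfrac32a^2-\sum h_j(t)e^{ijN^3t}.
\end{align*}
The coefficients $P_j$ and $h_j$ are smooth and vanish whenever $a(t)=0$. For fixed $\delta$, they and their first time derivatives are bounded uniformly in $N$. Define
\[
R_j(\cdot,t)=\mathcal R_{ijN^3}\big(P_j(\cdot,t),h_j(t)\big),\qquad W=W_0+\sum R_je^{ijN^3t}.
\]
The function $W$ is real and smooth, and $W=\bar w$ whenever $a(t)=0$. By \eqref{ode}, $|R_j|+|\partial_tR_j|\le C_\delta/N$.

From \eqref{mean} and \eqref{Psi} we obtain
\begin{equation}\label{resid}
W_t+W_{xxx}-g(W)_x=E_x,\qquad(W_x+W^2-\kappa^2)|_{x=0}=e_0(t),
\end{equation}
where
\begin{align*}
E&=g(W_0)-g(W)+3a^2\big(1-|\Psi(Nx)|^2\big)\bar w
+\int_0^x\Big(\dot a\re\big(e^{iN^3t}\Psi(Ny)\big)+\sum\partial_tR_j\,e^{ijN^3t}\Big)dy,\\
e_0&=\tfrac16\big(\chi^2v(\gamma,t)-v(\gamma_\delta,t)\big)+(W^2-W_0^2)|_{x=0}.
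\end{align*}
The term of $E$ containing $1-|\Psi|^2$ is $O(N^{-1/2})$ in $L^2(\Omega)$. The rest of $E$ is bounded by $C_\delta/N$, since $\Psi$ has a bounded primitive on $\R_+$. We can therefore fix $N=N(\delta)$ so large that
\begin{equation}\label{small}
|W|\le C,\qquad\|E\|_{L^2(\Omega\times(0,\tau))}\le\delta,\qquad|e_0|\le C(1-\chi^2)+C\delta.
\end{equation}
In particular, $\|e_0\|_{L^p(0,\tau)}\le C\delta^{1/p}$ for $p=2$ and for $p=3/2$.

\textbf{Step 2 - An exact solution.} Choose $\zeta\in C_c^\infty(0,\tau)$ with $0\le\zeta\le1$ and $\zeta=1$ on $[\delta,\tau-\delta]$. We look for a fixed point in $\mathcal Z$ of $\Phi(\eta)=\mathcal R(P(\eta),h(\eta))$, where
\[
P(\eta)=\zeta\big(g(W+\eta)-g(W)-E\big),\qquad h(\eta)=-\zeta\big(2W\eta+\eta^2+e_0\big)\big|_{x=0}.
\]
These are polynomials in $\eta$ of degree at most three. We estimate their terms in the norm $\|P\|_*+|h|_0$, using \eqref{small}.
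\begin{itemize}
\item The constant terms are at most $C\delta^{1/2}$.
\item The linear terms are at most $C[\eta]_0\le C\Gamma^{-1/3}[\eta]_{1/3}$.
\item The quadratic and cubic terms are multilinear maps on $\mathcal Z$ of norm at most $C_\Gamma$, independently of $\delta$, because $H^{1/3}(\R)\subset L^4(\R)\cap L^6(\R)$.
\end{itemize}
Fix $\Gamma$ large, independently of $\delta$. By \eqref{Ra}, for small $\delta$ the map $\Phi$ is a contraction of a ball of radius $C\delta^{1/2}$ in $\mathcal Z$, with $\|D\Phi\|\le\frac12$ there. Let $\eta$ be its fixed point.

We need a better bound in a weaker norm. The embedding $L^{3/2}(\R)\subset H^{-1/6}(\R)$ gives $|\zeta e_0|_{-1/6}\le C\delta^{2/3}$. So \eqref{Rb} yields
\[
\Gamma^{1/6}[\eta]_0+\|\eta_x\|_*\le C[\eta]_0+C_\Gamma\delta+C\delta^{2/3}.
\]
We may assume that $\Gamma$ was chosen large enough to absorb the first term on the right. Then
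\begin{equation}\label{gain}
\int_0^\tau\|\eta(t)\|_{H^1(\Omega)}^2dt\le C_\Gamma\delta^{4/3}.
\end{equation}

\textbf{Step 3 - Regularity.} We use the parameter trick of \cite{Ang}. The coefficients of $P(\eta)$ and $h(\eta)$ are smooth and compactly supported in $t$. Translating them in time by $\sigma$ gives maps $\Phi_\sigma$, and $(\sigma,\eta)\mapsto\Phi_\sigma(\eta)$ is smooth from $\R\times\mathcal Z$ to $\mathcal Z$. Since $\mathcal R$ commutes with time translations, $\eta(\cdot,\cdot+\sigma)$ is a fixed point of $\Phi_\sigma$. It tends to $\eta$ in $\mathcal Z$ as $\sigma\to0$. By the implicit function theorem it is a smooth function of $\sigma$ near $0$. Hence $\partial_t^m\eta\in\mathcal Z$ for all $m$. The equation $\eta_{xxx}=P(\eta)_x-\eta_t$ then gives, by induction, $\eta\in C^\infty(\overline\Omega\times\R)$.

\textbf{Step 4 - Return to KdV.} By \eqref{resid}, $w=W+\eta$ solves \eqref{mkdv} for $\delta\le t\le\tau-\delta$, and $w_x+w^2=\kappa^2$ at $x=0$. Therefore $u=-6(w_x+w^2-\kappa^2)$ is a smooth trajectory. By \eqref{gain}, there are times $t_0\in[\delta,2\delta]$ and $t_1\in[\tau-2\delta,\tau-\delta]$ with $\|\eta(t_i)\|_{H^1}^2\le C_\Gamma\delta^{1/3}$. At these times $W=\bar w$, so
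\[
u(\cdot,t_i)-v(\gamma_\delta(t_i)+\cdot\,,t_i)=-6(\eta_x+2\bar w\eta+\eta^2)(\cdot,t_i)\longrightarrow0\quad\text{in }H
\]
as $\delta\to0$. Since $t_0\to0$, $t_1\to\tau$ and $\gamma_\delta\to\gamma$ uniformly, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propO}]
Lemma \ref{lemA} and $n$ applications of Lemma \ref{lemB} give a chain of length $0$ that joins $O_0$ to $O_1$. Apply Lemma \ref{lemAv} to its only curve.
\end{proof}

\subsection{Reaching the end states exactly}
The next lemma is a variant of the local results of \cite{Ros,Zha,GG08}, and we prove it by the usual duality method.

\begin{lem}\label{lemLoc}
Let $\bar u$ be a smooth trajectory on $[0,T]$. If $y_0,y_1\in H$ are small enough, there are admissible inputs that steer $\bar u(0)+y_0$ to $\bar u(T)+y_1$, with $\|u-\bar u\|_{X_T}\le C(\|y_0\|+\|y_1\|)$.
\end{lem}

\begin{proof}
Put $b=1+\bar u$. Consider $y_t+y_{xxx}+(by)_x=0$ with zero initial datum and the boundary conditions of \eqref{lin}. We claim that the bounded map $\Lambda:(U,V)\mapsto y(T)$ from $H_0^1(0,T)\times L^2(0,T)$ to $H$ is onto.

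For $\varphi_T\in H$, let $\varphi$ solve
\[
\varphi_t+\varphi_{xxx}+b\varphi_x=0,\qquad\varphi(0,t)=\varphi_x(0,t)=\varphi(L,t)=0,\qquad\varphi(\cdot,T)=\varphi_T.
\]
After the reflection $(x,t)\mapsto(L-x,T-t)$, Proposition \ref{propL} and Lemma \ref{lemSm} apply. So $\varphi\in X_T$, and $\varphi$ is smooth for $0<t<T$. For $U,V\in C_c^\infty(0,T)$ we have
\[
(\Lambda(U,V),\varphi_T)=\int_0^T\big(V\varphi_x(L,t)-U\varphi_{xx}(L,t)\big)dt.
\]
Also $\frac d{dt}\|\varphi\|^2=\varphi_x(L,t)^2+\int_0^Lb_x\varphi^2dx$. Integrating from $t$ to $T$ and averaging in $t$ gives
\[
\|\varphi_T\|^2\le\|\Lambda^*\varphi_T\|_{H_0^1\times L^2}^2+C\|\varphi\|_{L^2(0,T;H)}^2.
\]
The map $\varphi_T\mapsto\varphi\in L^2(0,T;H)$ is compact by the Aubin--Lions lemma. Hence $\Lambda^*$ is bounded below provided that it is injective. If $\Lambda^*\varphi_T=0$, then $\varphi$, $\varphi_x$ and $\varphi_{xx}$ vanish at $x=L$. Extending $\varphi$ by zero and applying (UC) on relatively compact subintervals of $(0,T)$, we get $\varphi=0$. This proves the claim.

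Fix a bounded right inverse of $\Lambda$. Given $\tilde y\in X_T$, use it to choose inputs for which the solution of $y_t+y_{xxx}+(by)_x=-\tilde y\tilde y_x$ goes from $y_0$ to $y_1$. By \eqref{bil},
\[
\|y\|_{X_T}\le C\big(\|y_0\|+\|y_1\|+\|\tilde y\|_{X_T}^2\big),
\]
and the corresponding bound holds for differences. For small $y_0$ and $y_1$, the map $\tilde y\mapsto y$ is thus a contraction of the ball of radius $2C(\|y_0\|+\|y_1\|)$. Its fixed point gives $u=\bar u+y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmT}]
(i) Let $T'=T/10$. The solution starting at $u_0$ with zero inputs is a smooth trajectory on $[T',2T']$, by Lemma \ref{lemSm}. By Lemma \ref{lemLoc}, the states reachable from $u_0$ in time $2T'$ include an open ball $O_0$.

Let $\check u$ be the solution starting at $u_1(L-\cdot)$ with zero inputs. By \eqref{test}, the function $\check u(L-x,2T'-t)$ solves \eqref{kdv} with $U=0$ and $V=-\check u_x(0,2T'-\cdot)\in L^2(0,2T')$. It ends at $u_1$, and it is a smooth trajectory on $[0,T']$. By Lemma \ref{lemLoc}, all states in some open ball $O_1$ can be steered to $u_1$ in time $2T'$.

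Proposition \ref{propO} connects a point of $O_0$ to a point of $O_1$ in time at most $T'$. So any state can be steered to any other in time at most $T/2$. To arrive exactly at time $T$, go from $u_0$ to $0$, wait there, and go from $0$ to $u_1$.

(ii) Now let $T'=T/4$. Lemma \ref{lemLoc} with $\bar u=0$ gives the assertion, in time $T'$, for $\|u_0\|$ less than some $\varepsilon_0>0$.

Next let $\varepsilon_0\le\|u_0\|\le R$. With zero inputs the solution is bounded in $X_{T'}$. So at some time in $[0,T']$ it lies in a compact subset $\mathcal K$ of $H$, namely a closed ball of $H^1$ depending only on $R$. By (i), each point of $\mathcal K$ can be steered to $0$ in time $T'$. By Theorem \ref{thmW}(i), the same inputs bring a neighborhood of that point into $\{\|u\|<\varepsilon_0\}$, along uniformly bounded solutions. Finitely many of these neighborhoods cover $\mathcal K$. Thus $u_0$ can be steered to $0$ within time $3T'$, with $\|u(t)\|\le C_R\le C_R\varepsilon_0^{-1}\|u_0\|$.

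It remains to bring any state with $\|u_0\|\ge1$ into a fixed ball in time $T'$. Put $t_*=1/\|u_0\|$ and $b(t)=4/(t+t_*)$, and take $U=Lb$ and $V=b$. By \eqref{lift}, the function $y=u-bx$ satisfies
\[
\frac d{dt}\|y\|\le-\frac2{t+t_*}\|y\|+\frac C{(t+t_*)^2}\quad\text{on }[0,T'],\qquad\|y(0)\|\le\frac C{t_*},
\]
where $C=C(L,T)$. Multiplying by $(t+t_*)^2$ and integrating, we find $\|u(t)\|\le C/(t+t_*)$. Hence $\|u(t)\|\le C\|u_0\|$ on $[0,T']$, and $\|u(T')\|\le C/T'$.
\end{proof}

\section{Well-posedness}\label{secW}
This section supplies the estimates used above. The arguments are the standard ones of \cite{Ros,BSZ}, adapted to include condition (R). The inequality $\|y\|_{L^\infty}^2\le C\|y\|\|y\|_{H^1}$ gives
\begin{equation}\label{L4}
\|u\|_{L^4(0,T;L^\infty(\Omega))}\le C\|u\|_{X_T}.
\end{equation}
By H\"older's inequality it follows that
\begin{equation}\label{bil}
\|(uv)_x\|_{L^1(0,T;H)}+\|(uv)(L,\cdot)\|_{L^{4/3}(0,T)}\le CT^{1/4}\|u\|_{X_T}\|v\|_{X_T}.
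\end{equation}
Continuity in time plays no role in these two bounds.

\subsection{Linearised model}
\begin{prop}\label{propL}
In both cases (D) and (R), $A$ generates a contraction semigroup. Let $u_0\in H$, $f\in L^1(0,T;H)$ and $V\in L^2(0,T)$. In case (D), let $U\in W^{1,1}(0,T)$ and put $J=|U(0)|+\|\dot U\|_{L^1}$. In case (R), let $Z\in L^{4/3}(0,T)$ and put $J=\|Z\|_{L^{4/3}}$.
\begin{enumerate}
\item[(i)] Problem \eqref{inh} has a solution $u\in X_T$, unique even in $L^\infty(0,T;H)$. It has a trace $u_x(0,\cdot)\in L^2(0,T)$, and
\[
\|u\|_{X_T}+\|u_x(0,\cdot)\|_{L^2}\le C_T\big(\|u_0\|+\|f\|_{L^1(0,T;H)}+\|V\|_{L^2}+J\big),
\]
where $C_T$ is nondecreasing in $T$.
\item[(ii)] Let $\varphi\in H^3(\Omega)$ with $\varphi(0)=0$, and with $\varphi(L)=0$ in case (D). Then
\begin{multline}\label{test}
\frac d{dt}(u,\varphi)=(u,\varphi'+\varphi''')+(f,\varphi)-u_x(0,t)\varphi'(0)\\
+V\varphi'(L)-U\varphi''(L)-\big((\mu+1)U+Z\big)\varphi(L).
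\end{multline}
\item[(iii)] Let $m(x)=1$ or $m(x)=1+x$. In case (R), and in case (D) with $U=0$,
\begin{multline}\label{mult}
\frac d{dt}\int_0^Lmu^2dx+m'\int_0^L(3u_x^2-u^2)\,dx+u_x(0,t)^2\\
+m(L)\big((2\mu+1)U^2+2ZU-V^2\big)-2m'UV=2\int_0^Lmfu\,dx.
\end{multline}
\item[(iv)] Existence and uniqueness in $X_T$, and the estimate in (i), persist if we add to the equation a term $(bu)_x$ with $b\in X_T$, or a term $bu_x$ with $b$ bounded. The constant then depends also on the norm of $b$.
\end{enumerate}
\end{prop}

\begin{proof}
The operator $A$ is closed and densely defined, and
\[
\re(Ay,y)=-(\mu+\tfrac12)|y(L)|^2-\tfrac12|y'(0)|^2\le0.
\]
Together with \eqref{diss}, this gives the semigroup \cite[Corollary I.4.4]{Pazy}. Uniqueness follows by testing \eqref{weak} with orbits of the adjoint semigroup.

In case (D), subtracting $xU(t)/L$ reduces the problem to $U=0$. Suppose first that $u_0$, $f$, $V$ and $Z$ are smooth and compactly supported. After a polynomial lifting of the boundary data is subtracted, the semigroup gives a solution in $C([0,T];H^3)\cap C^1([0,T];H)$. Integration by parts yields \eqref{test} and \eqref{mult}. Take $m=1+x$ in \eqref{mult}, and use the bounds
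\[
2|UV|\le U^2+V^2,\qquad\int_0^T|ZU|\,dt\le C\|Z\|_{L^{4/3}}\|u\|_{X_T},
\]
the second of which follows from \eqref{L4}. The inequalities of Gronwall and Young give the estimate in (i). Statements (i)--(iii) then extend to general data by density.

In (iv), on a time interval of length $T_0\le1$ the added term has norm at most $CT_0^{1/4}$ as a map from $X_{T_0}$ to $L^1(0,T_0;H)$. So the contraction principle applies on successive short intervals.
\end{proof}

\subsection{Nonlinear model}
\begin{proof}[Proof of Theorem \ref{thmW}]
\textbf{Step 1 - Local solutions.} In (i) we may assume that $U\in H^1(0,T)$, by treating the pieces in turn. Map $\tilde u\in X_{T_0}$ to the solution of \eqref{inh} with $f=-\tilde u\tilde u_x$. In (ii), use case (R) with $Z=F_1(\tilde u)-\frac13\tilde u(L,\cdot)^2$ and $V=F_2(\tilde u)$. By Proposition \ref{propL} and \eqref{bil}, for $T_0\le1$ this map has Lipschitz constant at most $CT_0^{1/4}(1+\varrho)$ on the ball of radius $\varrho$. This gives a unique local solution, with Lipschitz dependence on $u_0$, on an interval whose length is uniform for bounded data. In (ii) it also gives $\|u\|_{X_{T_0}}\le C\|u_0\|$.

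\textbf{Step 2 - Global solutions.} It suffices to bound $\|u(t)\|$ and repeat Step 1. In (ii), use \eqref{mult} with $m=1$. Since $2(f,u)=-\frac23U^3$, the cubic terms cancel, and
\begin{equation}\label{energyF}
\frac d{dt}\|u\|^2+u_x(0,t)^2+(2\mu+1)U^2=F_2(u)^2-2F_1(u)U.
\end{equation}
Thus $\frac d{dt}\|u\|^2\le|F(u)|^2\le C\|u\|^2$.

In (i), put $b=U/L$ and $y=u-bx$. Then $y$ vanishes at both endpoints, $y_x(L,t)=V-b$, and
\[
y_t+y_x+y_{xxx}+yy_x+b(xy)_x=-(\dot b+b^2)x-b.
\]
By \eqref{mult},
\begin{equation}\label{lift}
\frac d{dt}\|y\|^2\le(V-b)^2-b\|y\|^2+2\|(\dot b+b^2)x+b\|\,\|y\|.
\end{equation}
Gronwall's inequality completes the proof in both cases.
\end{proof}

We finish with the smoothing property of the uncontrolled problem (compare \cite{BSZ}).

\begin{lem}\label{lemSm}
Let $y\in X_T$ solve either \eqref{kdv}, or $y_t+y_{xxx}+by_x=0$ with $b\in C^\infty(\overline\Omega\times[0,T])$, under the conditions $y(0,t)=y(L,t)=y_x(L,t)=0$. Then $y\in C^\infty(\overline\Omega\times(0,T))$.
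\end{lem}

\begin{proof}
Suppose that $y,\dots,\partial_t^jy$ have the regularity of $X_T$ on every compact subinterval of $(0,T)$. This holds for $j=0$. Take such a subinterval and translate it to $[0,T_0]$. Let $d$ be a difference quotient in time of $\partial_t^jy$. All bounds below are uniform in the step of the quotient.

By the equation, $d$ is bounded in $L^2(0,T_0;H^{-2})$. Also $d$ solves a linear problem covered by Proposition \ref{propL}(iv), with homogeneous boundary conditions. Its source is bounded in $L^1(0,T_0;H)$, by \eqref{bil} and the induction hypothesis. Apply that proposition to $t^3d$, and use $\|d\|\le C\|d\|_{H^{-2}}^{1/3}\|d\|_{H^1}^{2/3}$. We get
\[
\|t^3d\|_{X_{T_0}}\le C+C\|t^2d\|_{L^2(0,T_0;H)}\le C+C\|d\|_{L^2(0,T_0;H^{-2})}^{1/3}\|t^3d\|_{X_{T_0}}^{2/3}.
\]
So $t^3d$ is bounded in $X_{T_0}$, and $t^3\partial_t^{j+1}y\in L^\infty(0,T_0;H)\cap L^2(0,T_0;H^1)$. This function satisfies \eqref{weak} with $c=0$ and a source in $L^1(0,T_0;H)$, so it belongs to $X_{T_0}$. By induction, all time derivatives of $y$ have this regularity. The equation then gives the derivatives in $x$.
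\end{proof}

\section{Using a single controller}\label{secOne}
In \cite[Section 4.1]{OB}, a small decay rate is obtained with $V=0$. We now find the threshold for this case. Consider the problem
\begin{equation}\label{over}
\varphi'''+\varphi'=\lambda\varphi,\qquad\varphi(0)=\varphi'(0)=\varphi(L)=\varphi''(L)=0.
\end{equation}
Let $r_*(L)$ be the infimum of $-\re\lambda$ over all $\lambda\in\mathbb C$ for which \eqref{over} has a nonzero solution. If there is no such $\lambda$, put $r_*(L)=\infty$. This is the case except for a discrete set of lengths \cite{GG10}, which is described explicitly in \cite{NgD}.

\begin{thm}
We have $r_*(L)>0$. If $0<r<r_*(L)$, both parts of Theorem \ref{thmS} hold with $V=0$. If $r>r_*(L)$ and $V=0$, no choice of the inputs $U$ makes the solutions of \eqref{kdv} satisfy \eqref{decay}, with one constant $C$, for all small $u_0$.
\end{thm}

\begin{proof}
In both cases (D) and (R), the nonzero solutions of \eqref{over} are exactly the eigenfunctions of $A^*$ for which the first component of $\mathbf b(\varphi)$ vanishes. We saw in Section \ref{secLin} that in case (R) all eigenvalues have negative real part, and that finitely many lie in each right half-plane. So $r_*>0$.

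If $r<r_*$, choose $r'\in(r,r_*)$ in Section \ref{secLin}. The Hautus test then holds for the first column of $B$ alone. Hence the gains can be chosen with second row zero, and the proof of Theorem \ref{thmS} is otherwise unchanged.

If $r>r_*$, take a nonzero solution of \eqref{over} with $\re\lambda>-r$. Put $I(t)=\int_0^Lu\varphi\,dx$. When $V=0$, \eqref{weak} gives
\[
\dot I=\lambda I+\frac12\int_0^Lu^2\varphi'\,dx,
\]
whatever $U$ is. Take $u_0=\varepsilon p$, where $p\in H$ and $\int_0^Lp\varphi\,dx\ne0$. If \eqref{decay} held, then $I(t)=e^{\lambda t}I(0)+O(\varepsilon^2)$ for each fixed $t$, while $|I(t)|\le C\varepsilon e^{-rt}$. Dividing by $\varepsilon$ and letting $\varepsilon\to0$, we would get $e^{t\re\lambda}\le Ce^{-rt}$ for all $t$. This is false.
\end{proof}

\begin{rem}
The Neumann controller alone gives no global result, for any $L$. Let $\lambda_j(u)$ be the $j$-th Dirichlet eigenvalue of $-\partial_x^2-u/6$ on $\Omega$. By \cite[Lemma 3.1]{ZL}, the sign of $\lambda_j(u(t))-\frac14$ is constant along every solution of \eqref{kdv} in $X_T$ with $U=0$. Choose $j$ with $\lambda_j(0)>\frac14$, and let $u_0$ be a constant so large that $\lambda_j(u_0)<\frac14$. Then no input $V$ makes $u(t)$ tend to $0$ in $H$. So the Dirichlet controller cannot be omitted from Theorem \ref{thmS}(i) or from Theorem \ref{thmT}. We do not know whether Theorem \ref{thmT}(i) holds with $V=0$.
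\end{rem}

\end{document}
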